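\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\,\mathrm{d}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\title[Decay of correlations for gradient fields]{On the decay of correlations for gradient fields without uniform convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
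We consider gradient Gibbs measures for fields $\phi:\Z^d\to\R^m$, $d\geq2$, whose potential is strictly convex in a power-law sense and grows superlinearly and at most polynomially. The Hessian may vanish or be unbounded, and no smoothness or symmetry is required; $\sum_i|\nabla_i\phi|^p$ with $1<p<\infty$ is an example. For scalar fields with Hessian bounded from above and below, Delmotte and Deuschel showed that gradient covariances are $O(|x|^{-d})$. We prove this bound for the whole class, for every $m$ and every tilt, uniformly in the volume. The exponent is optimal for each of these potentials.
\end{abstract}

\maketitle

This paper is concerned with the decay of correlations in lattice gradient models in dimension $d\geq2$. We treat fields $\phi:\T\to\R^m$ on the torus $\T=(\Z/N\Z)^d$, with any number $m\geq1$ of components. The gradient $\nabla\phi(x)\in\R^{m\times d}$ has the columns $\nabla_i\phi(x)=\phi(x+e_i)-\phi(x)$. Given a potential $V:\R^{m\times d}\to\R$ and a tilt $\xi\in\R^{m\times d}$, the Gibbs measure is the probability measure
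\[
\mu_N(\mathrm d\phi)\propto e^{-H(\phi)}\d\phi,\qquad H(\phi):=\sum_{x\in\T}V(\xi+\nabla\phi(x)),
\]
on the space of fields with mean zero. For $m=1$ and $V(\eta)=\sum_iU(\eta_i)$ this is the $\nabla\phi$ interface model, and for $m=d$ it describes an anharmonic crystal \cite{BLL}. Our only assumptions are that $V$ is convex and that, for some $K\geq2$ and all $\eta,\zeta\in\R^{m\times d}$ with $|\zeta|\leq1$,
\begin{gather}
K^{-1}|\eta|^{1+\frac1K}-K\leq V(\eta)\leq K(1+|\eta|)^K,\label{growth}\\
V(\eta+\zeta)+V(\eta-\zeta)-2V(\eta)\geq K^{-1}(1+|\eta|)^{-K}|\zeta|^K.\label{strict}
\end{gather}
These conditions hold for $|\eta|^p$ and for $\sum_i|\eta_i|^p$ whenever $1<p<\infty$. They persist if $V$ is multiplied by an inverse temperature, or if a convex function of polynomial growth is added to it. In particular, they hold for all uniformly convex potentials of polynomial growth.

\medskip

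For the Gaussian free field one has
\begin{equation}\label{goal}
\bigl|\Cov\bigl(\nabla_i\phi(0),\nabla_j\phi(x)\bigr)\bigr|\leq C(1+|x|)^{-d}.
\end{equation}
Following the approach of Naddaf and Spencer \cite{NS}, Delmotte and Deuschel \cite{DD} proved \eqref{goal} for the interface model with $0<c\leq U''\leq C$. The decay of gradient correlations for more general potentials is one of the open questions listed by Mi{\l}o\'s and Peled \cite{MiP}. Here we prove \eqref{goal} for every convex potential satisfying \eqref{growth}\&\eqref{strict}, together with its space-time version. The bound holds for general local observables, including the energy density.

\medskip

The known extensions of \cite{DD} go in a different direction. Cotar and Deuschel \cite{CD} treat non-convex perturbations at high temperature. Hilger \cite{Hilger} treats small perturbations of the Gaussian model by a renormalization group method, which also applies for $m>1$. Buchholz, Cotar and Schweiger \cite{BCS} obtain \eqref{goal} at zero tilt for even, possibly non-convex $U$ with bounded $U''$ and $U'(s)\geq\alpha s$ for $s\geq0$, where $\alpha>0$. For the heat kernels that arise when $U''$ is bounded only from below, Deuschel, Kumagai and Slowik \cite{DKS} prove sharp on-diagonal gradient bounds; their Green function bounds assume in addition an off-diagonal estimate. For degenerate convex $U$, Magazinov and Peled \cite{MaP} and Dario \cite{Dario} bound the fluctuations of the height. To our knowledge, \eqref{goal} was open for $U(s)=s^4$. For $m>1$ it was open outside perturbative regimes, even with a Hessian bounded from above and below.

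\medskip

By the Helffer--Sj\"ostrand formula, a covariance is a time integral of the mixed second derivative of a heat kernel, whose coefficients are the Hessian of $V$ along the Langevin dynamics. In our setting this kernel belongs to a degenerate parabolic \emph{system}, so neither a maximum principle nor the Nash--Aronson theory is available. The main point of the proof is a bound on the gradient at one point that holds for \emph{all} local solutions at once, with a random constant that has a moment of order larger than one. Applying it in each of the two variables of the kernel gives the result.

Several ingredients have precedents. Conlon, Giunti and Otto \cite{CGO} derived Delmotte--Deuschel bounds for uniformly elliptic, time-independent systems from stationarity and a compactness estimate for families of solutions. Giunti and Otto \cite{GO} applied Gehring's lemma to the mixed derivative of the Green function of such systems. We use both techniques; for us, the gain of integrability is what absorbs the degeneracy without a loss in the exponent. Gehring--Meyers estimates above a random scale appear, for degenerate elliptic equations, in \cite{CG}; see also \cite{BK}. Recovering ellipticity by averaging the coefficients in time is due to Mourrat and Otto \cite{MO}; it was developed in \cite{BR} and brought to the interface model in \cite{Dario}.

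\medskip

We remark that our assumptions exclude potentials with affine pieces, with linear growth, or with a hard core. We make no claim about these.

\bigskip

{\bf Notation and known facts.} Functions on $\T$ are identified with periodic functions on $\Z^d$. For $x\in\Z^d$, $|x|$ is the maximum norm; a point of $\T$ is represented by an element of smallest norm. We denote by $\nabla^*$ the adjoint of $\nabla$ in $\ell^2(\T)$ and by $\tau_x$ the shift by $x$. An \emph{observable of size $M$} is a function $F=f\bigl((\nabla\phi(y))_{|y|\leq M}\bigr)$, where $f$ is locally Lipschitz and $|f'(\eta)|\leq M(1+|\eta|)^M$ almost everywhere. The symbol $\lesssim$ stands for an inequality up to a constant that depends only on $d$, $m$, $K$ and an upper bound for $|\xi|$. Subscripts indicate further dependencies. No constant depends on $N$.

\smallskip

Let $V\in C^2$. Modulo constant fields, the Langevin dynamics
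\[
\mathrm d\phi_t=-\nabla^*V'(\xi+\nabla\phi_t)\d t+\sqrt2\d B_t,
\]
driven by independent standard Brownian motions $B(x)$ in $\R^m$, is a non-explosive ergodic diffusion that is reversible for $\mu_N$. We take its stationary version, indexed by $t\in\R$, with filtration $(\F_t)$, and set $a(t,x):=V''(\xi+\nabla\phi_t(x))\geq0$. Let $P(t,s)$ be the solution operator on $\T$ of the equation with the sign $+$ in
\begin{equation}\label{pde}
\pm\partial_tu+\nabla^*a\nabla u=0 .
\end{equation}
It is a contraction on $\ell^2(\T;\R^m)$, and $P(t,0)$ is the derivative of the map $\phi_0\mapsto\phi_t$. Differentiating the covariance in time therefore gives the Helffer--Sjöstrand formula \cite{HS,NS,GOS}: for $C^1$ observables $F,G$ with gradients $\partial F,\partial G\in\ell^2(\T;\R^m)$ and $t_0\geq0$,
\begin{equation}\label{HS}
\Cov\bigl(F(\phi_0),G(\phi_{t_0})\bigr)=\int_{t_0}^\infty\E\bigl[\partial G(\phi_t)\cdot P(t,0)\partial F(\phi_0)\bigr]\d t.
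\end{equation}
The mixed derivative of the heat kernel is the linear map $\Gamma(t,x)$ on $\R^{m\times d}$ given by
\[
\Gamma(t,x)\zeta:=\nabla\bigl(P(t,0)\nabla^*(\zeta\delta_0)\bigr)(x).
\]

\section{Main result}

\begin{theorem}\label{t.main}
Let $d\geq2$, $m\geq1$, $N\geq2$ and $\xi\in\R^{m\times d}$. Let $V$ be convex and satisfy \eqref{growth}\&\eqref{strict}, and let $F,G$ be observables of size $M$. Then the following holds for all $x\in\T$ and $t\geq0$.
\begin{itemize}
\item[(a)] Under the Gibbs measure,
\[
|\Cov_{\mu_N}(F,\tau_xG)|\lesssim_M(1+|x|)^{-d}.
\]
\item[(b)] If $V\in C^2$, then along the Langevin dynamics
\[
\bigl|\Cov\bigl(F(\phi_0),\tau_xG(\phi_t)\bigr)\bigr|\lesssim_M(1+|x|+\sqrt t)^{-d}.
\]
\item[(c)] If $V\in C^2$, then for an exponent $p_0>1$ depending only on $d,m,K$ and $|\xi|$,
\[
\E\bigl[|\Gamma(t,x)|^{p_0}\bigr]^{\frac1{p_0}}\lesssim(1+|x|+\sqrt t)^{-d-2}.
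\]
\end{itemize}
\end{theorem}

The constants in (b) and (c) involve no upper bound on $V''$. In infinite volume we obtain:

\begin{corollary}\label{cor}
Let $V$ and $\xi$ be as in Theorem \ref{t.main}. The laws of $\nabla\phi$ under $\mu_N$ are tight. Every limit point $\mu$ as $N\to\infty$ satisfies the bound in {\rm(a)} for all $x\in\Z^d$, and is mixing under the shifts. Moreover, the first component $\phi^1$ satisfies
\[
\sum_{i=1}^d\sum_{x\in\Z^d}\bigl|\Cov_\mu\bigl(\nabla_i\phi^1(0),\nabla_i\phi^1(x)\bigr)\bigr|=+\infty .
\]
Hence there is no such $V$ and $\xi$ for which the exponent $d$ can be increased.
\end{corollary}

\section{Proofs}

Replacing $V$ by $V(\xi+\cdot)$ and enlarging $K$, we assume $\xi=0$. Until Step 7 we also assume $V\in C^2$. Convexity and \eqref{growth} give $|V'(\eta)|\lesssim(1+|\eta|)^K$.

A \emph{cell} is a point $z=(n,x)\in\Z\times\Z^d$; it stands for the segment $[n,n+1]\times\{x\}$. We put $|z|:=\max\{|n|^{1/2},|x|\}$. For real $r\geq1$, the \emph{cylinder} $Q_r(z):=\{z':|z'-z|\leq r\}$ has cardinality comparable to $r^{d+2}$, and $Q_r:=Q_r(0)$. For a finite set $Q$ and $p>0$ we use the averaged norms and the local means
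\[
\|f\|_{p,Q}:=\Bigl(\frac1{|Q|}\sum_Q|f|^p\Bigr)^{\frac1p},\qquad A_rf(z):=\frac1{|Q_r|}\sum_{Q_r(z)}f.
\]

Besides standard stochastic calculus and the Hardy--Littlewood maximal theorem, we need two facts from convex geometry:
\begin{itemize}
\item (Pr\'ekopa--Leindler.) If $f,g,h\geq0$ are measurable functions on a Euclidean space and $h(\frac{\phi+\phi'}2)^2\geq f(\phi)g(\phi')$ for all $\phi,\phi'$, then $(\int h)^2\geq\int f\int g$.
\item (Borell \cite{Borell}.) Under a log-concave probability measure, the $L^p$-norm of a seminorm is at most $Cp$ times its $L^1$-norm, for all $p\geq1$ and with a universal $C$.
\end{itemize}

\medskip

\noindent{\it Proof of Theorem \ref{t.main}.} There are seven steps. Steps 1 and 2 are probabilistic: they show that the coefficients, integrated over unit time intervals, are elliptic, with constants whose averages over large cylinders are bounded with high probability. Steps 3 and 4 give a reverse H\"older inequality and higher integrability for a single solution of \eqref{pde}. In Step 5 we pass to a bound common to all solutions. Step 6 proves (c), and Step 7 deduces (a) and (b).

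\bigskip

{\bf Step 1. Averages of the gradient.} Consider random variables $W(z)\geq0$ such that $W(z)$ arises from $W(0)$ by shifting the dynamics by $z$. We call $W$ \emph{tame} if for every $p\geq1$ there is $\Lambda_p\lesssim_p1$ such that
\begin{equation}\label{tame}
\E\bigl[(\|W\|_{p,Q_r}^p-\Lambda_p)_+^k\bigr]\lesssim_{p,k}r^{-k}\qquad\text{for all $k\geq1$ and $1\leq r\leq N$.}
\end{equation}
Taking $r=1$ shows that all moments of a tame field are bounded. Tameness is preserved under sums, products, positive powers, translations in $x$, and passage to a smaller field. We claim:
\begin{itemize}
\item[(i)] The fields $|\nabla\phi_n(x)|$ and $\int_n^{n+1}|\nabla\phi_t(x)|^j\d t$, for any fixed $j\geq1$, are tame.
\item[(ii)] Let $W(n,x)$ be $\F_{n+1}$-measurable. Suppose that for every $p\geq2$ there is a tame field $T_p$ with the same measurability such that $\E[W(n,x)^p|\F_n]\leq\E[T_p(n,x)|\F_n]$. Then $W$ is tame.
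\end{itemize}

For (ii), note first that $W$ has bounded moments of all orders. For fixed $x$, the variables $\Delta:=W^p-T_p-\E[W^p-T_p|\F_n]$ are martingale differences in $n$, and $W^p\leq T_p+\Delta$. A cylinder $Q_r$ has at least $r^2$ time levels, so Burkholder's inequality gives $\E|A_r\Delta(0)|^k\lesssim_{p,k}r^{-k}$. This proves (ii).

\smallskip

We turn to (i). By convexity and an integration by parts,
\[
\E\sum_{x\in\T}\bigl(V(\nabla\phi(x))-V(0)\bigr)\leq\E[\phi\cdot\partial H]=m(N^d-1).
\]
By translation invariance, \eqref{growth} and Borell's inequality, this yields
\begin{equation}\label{moments}
\E|\nabla\phi(0)|^p\lesssim_p1\qquad\text{for all }p\geq1.
\end{equation}
Next, the function $c(\eta,\eta'):=V(\eta)+V(\eta')-2V(\frac{\eta+\eta'}2)\geq0$ satisfies
\begin{equation}\label{cost}
|\eta|\lesssim c(\eta,\eta')^K+(1+|\eta'|)^{K^2}.
\end{equation}
To see this we may assume $\ell:=|\eta-\eta'|\geq4|\eta'|+2$. The function $g(s):=V(\eta'+\frac s\ell(\eta-\eta'))$ is convex, so
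\[
c(\eta,\eta')=\int_0^{\ell/2}\bigl(g'(s+\tfrac\ell2)-g'(s)\bigr)\d s\geq g'(\tfrac\ell2)-g'(1)\geq\tfrac2\ell\bigl(g(\tfrac\ell2)-g(0)\bigr)-g'(1).
\]
Since $|\frac{\eta+\eta'}2|\geq\frac\ell4$, assumption \eqref{growth} gives $\ell^{1/K}\lesssim c(\eta,\eta')+(1+|\eta'|)^K$, and \eqref{cost} follows.

We now use the Pr\'ekopa--Leindler inequality in the manner of Maurey \cite{Maurey}. Fix $p$ and $1\leq r\leq N$. By \eqref{moments} there is a set $\mathcal A$ with $\mu_N(\mathcal A)\geq\frac12$ on which $\sum_{|x|\leq r}(1+|\nabla\phi(x)|)^{K^2p}\lesssim_pr^d$. Define
\[
Z(\phi):=\inf_{\phi'\in\mathcal A}\ \sum_{x\in\T}c\bigl(\nabla\phi(x),\nabla\phi'(x)\bigr).
\]
The choice $f=e^{Z-H}$, $g=1_{\mathcal A}e^{-H}$, $h=e^{-H}$ gives $\E e^Z\leq2$. The box $\{|x|\leq r\}$ covers each point of $\T$ at most $3^d$ times. Summing the $p$-th power of \eqref{cost} over it, we obtain
\[
r^{-d}\sum_{|x|\leq r}|\nabla\phi(x)|^p\lesssim_p1+r^{-d}Z^{Kp}.
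\]
This gives the analogue of \eqref{tame} for spatial averages at a fixed time. Claim (i) follows by stationarity and Jensen's inequality in time.

\bigskip

{\bf Step 2. Ellipticity on unit time intervals.} For $z=(n,x)$ let $\bar a(z):=\int_n^{n+1}a(t,x)\d t$, and let $w(z)$ be its smallest eigenvalue. We claim that
\begin{equation}\label{X}
X:=1+\tr\bar a+w^{-1}\quad\text{is tame.}
\end{equation}
For $t\in[n,n+1]$ we write
\[
\eta_t:=\nabla\phi_t(x)=\eta_n+\beta_t+\int_n^tb_s\d s,\qquad\beta_t:=\sqrt2\,\nabla(B_t-B_n)(x).
\]
Here $|b_s|\lesssim\sum_{|y-x|\leq1}(1+|\nabla\phi_s(y)|)^K$. The rows of $\nabla B(x)$ are independent, with covariance $\delta_{ij}+1$ per unit time. Thus $\beta$ is a Brownian motion in $\R^{m\times d}$ with covariance $2\Sigma$, where $\Sigma\geq\mathrm{Id}$.

By Step 1, $\int|b|^2$ and $\sup|\beta|$ are tame, and hence so is $\sup|\eta|$; integrals and suprema are over $[n,n+1]$. It\^o's formula gives
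\[
\tr\bar a(z)\leq\tr(\bar a(z)\Sigma)=V(\eta_{n+1})-V(\eta_n)-\int V'(\eta)\cdot b\d t-\int V'(\eta)\cdot\mathrm d\beta .
\]
The modulus of the stochastic integral is tame by the Burkholder--Davis--Gundy inequality and (ii), with $T_p=C_p\int|V'(\eta)|^p\d t$. We conclude that
\[
T:=1+\tr\bar a+\sup|\eta|+\int|b|^2\d t\quad\text{is tame.}
\]

To control $w$, we show that there is $\lambda_0\lesssim1$ such that for all powers of two $\lambda\geq\lambda_0$,
\begin{equation}\label{small.w}
\P\bigl(w<\lambda^{-2K-1},\ T\leq\lambda\,\big|\,\F_n\bigr)\leq e^{-\lambda}.
\end{equation}
This implies \eqref{X}. Indeed, let $W$ be the sum of those $\lambda$ for which the event in \eqref{small.w} occurs. Its conditional moments are bounded, so it is tame by (ii), and in particular $w>0$ almost surely. By considering the largest power of two below $w^{-1/(2K+1)}$, we find $w^{-1/(2K+1)}\leq2(\lambda_0+T+W)$.

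\smallskip

We prove \eqref{small.w} for $n=0$, working conditionally on $\F_0$. Fix a unit vector $\zeta\in\R^{m\times d}$ and suppose first that $b=0$. In law we may then write $\eta_t=\eta_0+\beta'_t+\omega_t\zeta$, where $\omega$ is a standard real Brownian motion and $\beta'$ is an independent one with covariance $2\Sigma-\zeta\otimes\zeta$. Put $r:=1/\lambda$ and divide $[0,1]$ into $\lambda^2$ intervals $[s,s+r^2]$. By \eqref{strict},
\begin{equation}\label{mass}
\int_{-r}^r\partial_\zeta^2V(\eta+y\zeta)\d y\geq K^{-1}(1+|\eta|)^{-K}r^{K-1}\qquad\text{for all }\eta\in\R^{m\times d}.
\end{equation}
For $t\in[s,s+r^2]$, let $\nu_t$ be the probability density on $\R$ that is proportional to
\[
y\mapsto1_{[-r,r]}(y)\,\partial_\zeta^2V(\eta_0+\beta'_t+\omega_s\zeta+y\zeta),
\]
and let $J_s:=\int_s^{s+r^2}\nu_t(\omega_t-\omega_s)\d t$. Condition on $\beta'$ and on $\omega$ up to time $s$, which fixes the $\nu_t$. The one-dimensional heat kernel is $\gtrsim r^{-1}$ on $[-r,r]$ at times between $r^2/2$ and $r^2$, and it is at most $t^{-1/2}$ at time $t$. Therefore the conditional moments satisfy
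\[
\E J_s\gtrsim r,\qquad\E J_s^2\leq2\Bigl(\int_0^{r^2}t^{-\frac12}\d t\Bigr)^2=8r^2 .
\]
By the Paley--Zygmund inequality there is $c>0$ such that $J_s\geq cr$ with conditional probability at least $c$. So, outside an event of probability at most $e^{-c\lambda^2}$, this happens on one of the intervals. If also $\sup|\eta|\leq\lambda$, then \eqref{mass} yields
\[
\zeta\cdot\bar a\zeta=\int_0^1\partial_\zeta^2V(\eta_t)\d t\geq K^{-1}(2+\lambda)^{-K}r^{K-1}J_s\geq c'\lambda^{-2K}.
\]

For general $b$ we switch the drift off when $\int_0^t|b|^2$ reaches $\lambda$, which changes nothing on $\{T\leq\lambda\}$. By Girsanov's theorem, the modified process has no drift under an equivalent measure $\tilde\P$ with $\tilde\E(\mathrm d\P/\mathrm d\tilde\P)^2\leq e^\lambda$. By the Cauchy--Schwarz inequality,
\[
\P\bigl(\zeta\cdot\bar a\zeta<c'\lambda^{-2K},\ T\leq\lambda\,\big|\,\F_0\bigr)\leq e^{(\lambda-c\lambda^2)/2}.
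\]
Finally, take a $\lambda^{-2K-2}$-net of the unit sphere with $\lesssim\lambda^{(2K+2)md}$ points. On the event in \eqref{small.w}, some $\zeta$ in the net satisfies $\zeta\cdot\bar a\zeta<3\lambda^{-2K-1}$. A union bound proves \eqref{small.w} for $\lambda_0$ large.

\bigskip

{\bf Step 3. A reverse H\"older inequality.} This step is deterministic. We say that $u$ is a \emph{solution in} a cylinder if it satisfies \eqref{pde} on all its cells and is continuous in time at the sites of the cylinder and at those within distance one. The sign in \eqref{pde} is fixed but arbitrary. For $z=(n,x)$ we write $u(z):=u(n,x)$ and
\begin{gather*}
E_u(z):=\int_n^{n+1}(\nabla u\cdot a\nabla u)(t,x)\d t,\qquad\hat X(z):=\max_{|y-x|\leq1}X(n,y),\\
D_u(z):=\hat X(z)^{\frac32}\Bigl(\sum_{|y-x|\leq1}E_u(n,y)\Bigr)^{\frac12}.
\end{gather*}
Note that $u\mapsto D_u(z)$ is a seminorm. From now on we fix the exponents
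\[
\gamma:=\frac1{4(d+2)},\qquad p:=\frac3\gamma,\qquad\frac1q:=\frac12+\gamma,\qquad\frac1{q'}=\frac12-\gamma,\qquad\frac1\theta:=1+\gamma .
\]
We claim the following. Let $u$ be a solution in $Q_{16r}$ and let $1\leq\rho\leq3r$. Suppose that $Q_{3r}$ is covered by cylinders $Q_\rho(z_i)$, $z_i\in Q_{3r}$, on which $u$ has the same mean. Then
\begin{equation}\label{RH}
\|E_u\|_{1,Q_r}\lesssim\frac\rho r\,\|X\|_{p,Q_{16r}}^4\|E_u\|_{\theta,Q_{16r}} .
\end{equation}
For $\rho=3r$ one cylinder suffices, so in that case \eqref{RH} holds for every solution. By translation, the claim holds around any center.

\smallskip

We begin with a single cell $z=(n,x)$ and show that
\begin{equation}\label{cell}
\sup_{[n,n+1]}|\nabla u(\cdot,x)|+\sup_{[n,n+1]}|u(\cdot,x)-u(z)|+\int_n^{n+1}|a\nabla u|(t,x)\d t\lesssim D_u(z).
\end{equation}
By the Cauchy--Schwarz inequality, the integral is at most $(XE_u)^{1/2}(z)$. By the equation, the oscillations of $u(\cdot,x)$ and $u(\cdot,x+e_i)$ on $[n,n+1]$ are then $\lesssim\hat X(z)^{-1}D_u(z)$, and so is the oscillation of $\nabla u(\cdot,x)$. Hence, for $s\in[n,n+1]$,
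\[
w(z)|\nabla u(s,x)|^2\leq\nabla u(s,x)\cdot\bar a(z)\nabla u(s,x)\leq2E_u(z)+2\tr\bar a(z)\bigl(\operatorname{osc}\nabla u(\cdot,x)\bigr)^2\lesssim\hat X(z)^{-1}D_u(z)^2 .
\]
This proves \eqref{cell}. Since $\frac2q=\frac3p+\frac1\theta$, H\"older's inequality gives
\begin{equation}\label{D.E}
\|D_u\|_{q,Q_{15r}}^2\lesssim\|X\|_{p,Q_{16r}}^3\|E_u\|_{\theta,Q_{16r}} .
\end{equation}

\smallskip

Next comes Caccioppoli's inequality. Subtracting a constant, we assume that the common mean of $u$ is zero. Let $\chi(t,x)$ be a cut-off function which equals one on the cells of $Q_r$, is supported in those of $Q_{2r}$, and satisfies $|\nabla\chi|^2+|\partial_t\chi|\lesssim r^{-2}$. We test \eqref{pde} with $\chi^2u$ and use
\[
\nabla_i(\chi^2u)=\chi^2\nabla_iu+\nabla_i(\chi^2)\,u(\cdot+e_i),\qquad|\nabla_i(\chi^2)|\lesssim r^{-1}\chi+r^{-2}.
\]
In the term with $r^{-1}\chi$ we use $|a\nabla u|^2\leq|a|\,\nabla u\cdot a\nabla u$ and Young's inequality. In the term with $r^{-2}$ we use $|a\nabla u|\lesssim|a|(|u|+\max_i|u(\cdot+e_i)|)$. The time derivative is moved onto $\chi^2$. With \eqref{cell} and H\"older's inequality, we arrive at
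\begin{equation}\label{Cacc}
\|E_u\|_{1,Q_r}\lesssim r^{-2}\bigl\|X(|u|+D_u)^2\bigr\|_{1,Q_{3r}}\leq r^{-2}\|X\|_{p,Q_{3r}}\bigl\||u|+D_u\bigr\|_{q',Q_{3r}}^2 .
\end{equation}

\smallskip

It remains to estimate the last norm. For $z\in Q_{3r}$ and $1\leq\sigma\leq6r$ we have the Poincar\'e inequality
\begin{equation}\label{Poinc}
\|u-A_\sigma u(z)\|_{1,Q_\sigma(z)}\lesssim\sigma A_{2\sigma}D_u(z).
\end{equation}
Indeed, let $\psi\geq0$ be supported in the spatial box of $Q_\sigma(z)$, with $\sum\psi=1$, $\psi\lesssim\sigma^{-d}$ and $|\nabla\psi|\lesssim\sigma^{-d-1}$. At each integer time, the spatial Poincar\'e inequality bounds the mean of $|u-\sum\psi u|$ over the box by $C\sigma$ times the mean of $|\nabla u|$. By the equation, $|\partial_t\sum\psi u|\leq\sum|\nabla\psi||a\nabla u|$. In view of \eqref{cell}, these two bounds give \eqref{Poinc}.

Each $z\in Q_{3r}$ lies in some $Q_\rho(z_i)\subset Q_{2\rho}(z)$, on which $u$ has mean zero. So \eqref{Poinc} gives $|A_{2\rho}u(z)|\lesssim\rho A_{4\rho}D_u(z)$. We now apply \eqref{Poinc} to the successive halves of $2\rho$ and add up. With $\sigma$ ranging over those of the numbers $4\rho,2\rho,\rho,\dots$ that are at least one, we obtain
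\[
|u(z)|+D_u(z)\lesssim\sum_\sigma\sigma A_\sigma D_u(z).
\]
Since $(d+2)(\frac1q-\frac1{q'})=\frac12$, Young's convolution inequality yields $\|A_\sigma D_u\|_{q',Q_{3r}}\lesssim(r/\sigma)^{1/2}\|D_u\|_{q,Q_{15r}}$. Therefore
\[
\bigl\||u|+D_u\bigr\|_{q',Q_{3r}}\lesssim(r\rho)^{\frac12}\|D_u\|_{q,Q_{15r}} .
\]
Inserting this and \eqref{D.E} into \eqref{Cacc} proves \eqref{RH}.

\bigskip

{\bf Step 4. Higher integrability.} Let $\Lambda^p:=\Lambda_p+1$, with $\Lambda_p$ from \eqref{tame} for the field $X$. Let $r_*(z)$ be the smallest integer $r\geq1$ such that
\[
\|X\|_{p,Q_\rho(z)}\leq\Lambda\qquad\text{for all real $\rho$ with $r\leq\rho\leq N$.}
\]
The cylinder $Q_\rho(z)$ depends only on $\lfloor\rho^2\rfloor$. So \eqref{tame} and a union bound give $\P(r_*>r)\lesssim_kr^{-k}$ for every $k$. Hence the stationary field
\[
S:=\hat X^3r_*^{d+2}
\]
has bounded moments of all orders.

Let $L$ be a power of two with $22L\leq N$, and let $\square:=\{0,\dots,L^2-1\}\times\{0,\dots,L-1\}^d$. We claim that there are exponents $p_1>1$ and $p_2<\infty$, depending only on $d,m,K$, such that every solution $u$ in $Q_{22L}$ satisfies
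\begin{equation}\label{Meyers}
\|D_u^2\|_{p_1,\square}\lesssim\|S\|_{p_2,\square}\|E_u\|_{1,Q_{22L}} .
\end{equation}
We may assume $\|E_u\|_{1,Q_{22L}}=1$. Call $Q_r(z_0)$ \emph{good} if $r\geq r_*(z_0)$. For $z\in\square$, let $h(z)$ be the maximum of $1$ and of the numbers $\|E_u\|_{1,Q}$, where $Q$ ranges over the good cylinders of radius at most $L$ that contain $z$.

We subdivide $\square$ dyadically, splitting each cube into four parts in time and two in each space direction. We show that every cube $\square'$ so obtained satisfies
\begin{equation}\label{A1}
\|h\|_{1,\square'}\leq C_1\min_{\square'}h,\qquad\text{and that}\qquad\|h\|_{1,\square}\leq C_1,
\end{equation}
where $C_1\lesssim1$. Let $\ell$ be the spatial side of $\square'$ and let $h':=\min_{\square'}h\geq1$. If $Q_r(z_0)$ is good, meets $\square'$ and has $r\leq L$, then
\begin{equation}\label{enlarge}
\|E_u\|_{1,Q_{r'}(z_0)}\lesssim h'\qquad\text{for }r+\ell\leq r'\leq20L .
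\end{equation}
For $r'\leq L$ this holds because $Q_{r'}(z_0)$ is good and contains $\square'$. For $r'>L$ the left-hand side is $\lesssim1$, because $Q_{r'}(z_0)\subset Q_{22L}$.

By \eqref{enlarge} with $r'=2r$, the good cylinders with $r\geq\ell$ contribute at most $Ch'$ to $h$ on $\square'$. Suppose that there are also good cylinders with $r<\ell$ meeting $\square'$. Let $z_1$ be the center of one of them and put $U:=Q_{19\ell}(z_1)$. Any such cylinder $Q_r(z_0)$ has $Q_{16r}(z_0)\subset U$, and \eqref{RH} with $\rho=3r$ gives $\|E_u\|_{1,Q_r(z_0)}\lesssim\|E_u\|_{\theta,Q_{16r}(z_0)}$. If $\mathcal M$ denotes the uncentered maximal operator over cylinders, we thus have
\[
h\lesssim h'+\bigl(\mathcal M(1_UE_u^\theta)\bigr)^{\frac1\theta}\qquad\text{on }\square'.
\]
Since $\mathcal M$ is bounded on $\ell^{1/\theta}$, it follows that $\|h\|_{1,\square'}\lesssim h'+\|E_u\|_{1,U}\lesssim h'$, by \eqref{enlarge} again. For $\square'=\square$ only radii $r'>L$ were used, so $h'$ may be replaced by $1$. This proves \eqref{A1}.

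We conclude as in Gehring's lemma \cite{Gehring}. For $\lambda\geq C_1$, the maximal dyadic cubes on which the mean of $h$ exceeds $\lambda$ cover $\{h>\lambda\}$. On each of them the mean is at most $2^{d+2}\lambda$, and $h>\lambda/C_1$ by \eqref{A1}. Thus
\[
\sum_{\{h>\lambda\}}h\leq2^{d+2}\lambda\,\bigl|\{h>\lambda/C_1\}\bigr| .
\]
Multiplying by $\eps\lambda^{\eps-1}$ and integrating over $\lambda\geq C_1$ gives
\[
\sum_\square h\,(h^\eps-C_1^\eps)\leq2^{d+2}\eps\,C_1^{1+\eps}\sum_\square h^{1+\eps}.
\]
For $\eps>0$ small in terms of $C_1$ and $d$, we obtain $\|h\|_{1+\eps,\square}\lesssim1$.

Finally, $D_u^2\lesssim Sh$ on $\square$. If $r_*(z)\leq L$ this follows by using the good cylinder $Q_{r_*(z)}(z)$, and otherwise it follows from the normalization. H\"older's inequality now gives \eqref{Meyers}, with $p_1:=1+\frac\eps2$ and $\frac1{p_2}:=\frac1{p_1}-\frac1{1+\eps}$.

\bigskip

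{\bf Step 5. A bound common to all solutions.} For either sign in \eqref{pde}, define
\[
Y_R^\pm(z):=\sup\bigl\{D_u(z)^2\,:\,\text{$u$ is a solution in $Q_R(z)$ with }\|E_u\|_{1,Q_R(z)}\leq1\bigr\}.
\]
Solutions depend continuously on their data on the parabolic boundary, so countably many data suffice in the supremum. Hence $Y_R^\pm$ is a measurable, stationary field. We claim that
\begin{equation}\label{Y}
\E\bigl[Y_R^\pm(0)^{p_1}\bigr]\lesssim1\qquad\text{for }1\leq R\leq N .
\end{equation}
Trivially $Y_R^\pm\lesssim\hat X^3R^{d+2}$, so we may assume that $R$ is large. Let $k_0:=4(d+2)$, and let $L$ be the largest power of two with $(22\cdot16^{k_0}+1)L\leq R$. Let $\square$ be as in Step 4, and put
\[
r_i:=22\cdot16^iL,\qquad Q':=Q_{r_0},\qquad Q'':=Q_{r_{k_0}},\qquad\Xi:=\|X\|_{p,Q''}^{4k_0}.
\]
For $z\in\square$ the cylinder $Q_R(z)$ contains $Q''$ and has comparable cardinality. We fix the realization of $a$ and choose, for each $z\in\square$, a solution that attains at least half of $Y_R^\pm(z)$. The restrictions of these solutions to $Q''$ span a finite-dimensional space $\mathcal S$, and
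\begin{equation}\label{Y.S}
Y_R^\pm(z)\lesssim\sup\bigl\{D_u(z)^2:u\in\mathcal S,\ \|E_u\|_{1,Q''}\leq1\bigr\}\qquad\text{for all }z\in\square .
\end{equation}
Solutions of zero energy on $Q''$ have $D_u=0$ on $\square$, so we may replace $\mathcal S$ by a complement of these. We then choose a basis $u_1,u_2,\dots$ of $\mathcal S$ that is orthonormal for the quadratic form $\|E_u\|_{1,Q''}$ and orthogonal for $\|E_u\|_{1,Q'}$. We order it so that $\sigma_j:=\|E_{u_j}\|_{1,Q'}$ is non-increasing.

The $\sigma_j$ decay quickly, as one sees by iterating \eqref{RH}; for elliptic equations such an iteration is used in \cite{BH,BL}. Let $L^{-1}\leq\delta\leq1$. For $0\leq i<k_0$, cover $Q_{3r_i}$ by $\lesssim\delta^{-d-2}$ cylinders of radius $\delta r_i$. The solutions with mean zero on all these cylinders form a subspace of $\mathcal S$ of codimension at most $C_2\delta^{-d-2}$, where $1\leq C_2\lesssim1$. On this subspace, $k_0$ applications of \eqref{RH} and Jensen's inequality give
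\[
\|E_u\|_{1,Q'}\lesssim\delta^{k_0}\,\Xi\,\|E_u\|_{1,Q''}.
\]
For $2C_2\leq j\leq L^{d+2}$ we take $\delta=(2C_2/j)^{1/(d+2)}$ and use the min-max principle. For smaller $j$ we use $\sigma_j\lesssim1$. This gives
\begin{equation}\label{eigen}
\sigma_j\lesssim\Xi\,j^{-4}\qquad\text{for }j\leq J:=L^{d+2}.
\end{equation}

Let now $u=\sum_jc_ju_j$ with $\sum_jc_j^2\leq1$. If $\dim\mathcal S>J$, the tail $u':=\sum_{j>J}c_ju_j$ has $\|E_{u'}\|_{1,Q'}\leq\sigma_J$, and therefore $D_{u'}^2\lesssim\hat X^3J\sigma_J\lesssim\Xi S$ on $\square$. In all cases,
\[
D_u\leq\sum_{j\leq J}D_{u_j}+C(\Xi S)^{\frac12}\qquad\text{on }\square .
\]
The right-hand side does not depend on $u$. We apply \eqref{Meyers} to each $u_j$ and use \eqref{Y.S}\&\eqref{eigen}:
\[
\|Y_R^\pm\|_{p_1,\square}^{\frac12}\lesssim\|S\|_{p_2,\square}^{\frac12}\Bigl(\sum_{j\leq J}\sigma_j^{\frac12}+\Xi^{\frac12}\Bigr)\lesssim\bigl(\Xi\,\|S\|_{p_2,\square}\bigr)^{\frac12}.
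\]
By Jensen's inequality, $\Xi$ and $\|S\|_{p_2,\square}$ have bounded moments of all orders. By stationarity, $\E\,Y_R^\pm(0)^{p_1}=\E\|Y_R^\pm\|_{p_1,\square}^{p_1}$. This proves \eqref{Y}.

\bigskip

{\bf Step 6. The mixed derivative of the heat kernel.} We prove (c) with $p_0:=\frac{1+p_1}2$. Let $\varrho:=\max\{|x|,\sqrt t\}$ and $z:=(\lfloor t\rfloor,x)$. Since $P(t,0)$ is a contraction we have $|\Gamma|\lesssim1$, so we assume $\varrho\geq100$. Fix a unit vector $\zeta\in\R^{m\times d}$ and put
\[
u(s):=P(s,0)\nabla^*(\zeta\delta_0)\ \text{ for }s\geq0,\qquad u(s):=0\ \text{ for }s<0 .
\]
Then $\Gamma(t,x)\zeta=\nabla u(t,x)$. We write $\|\cdot\|$ for the norm of $\ell^2(\T;\R^m)$.

\smallskip

Suppose first that $t\leq N^2$, and let $R:=\varrho/10$. The cylinders $Q_R(z)$ and $Q_R(0)$ project injectively onto the torus. The function $u$ jumps only at time $0$ and at sites within distance one of the origin, so it is a solution in $Q_R(z)$. With $\mathcal E:=\sum_{Q_R(z)}E_u$, estimate \eqref{cell} gives
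\begin{equation}\label{first}
|\nabla u(t,x)|^2\lesssim Y_R^+(z)R^{-d-2}\mathcal E .
\end{equation}
Let $\chi$ be the indicator function, on $\R\times\T$, of the cells of $Q_R(z)$. Let $v$ solve
\[
-\partial_sv+\nabla^*a\nabla v=\nabla^*(\chi a\nabla u)\ \text{ on }\R\times\T,\qquad v(s)=0\ \text{ for large $s$.}
\]
Testing with $v$ gives $\int\sum_\T\nabla v\cdot a\nabla v\d s\leq\mathcal E$. Testing with $u$ on $s>0$ gives $\mathcal E=\zeta\cdot\nabla v(0,0)$. The source vanishes on $Q_R(0)$, so $v$ is a solution there, with the sign $-$. Hence
\[
\mathcal E^2\leq|\nabla v(0,0)|^2\lesssim Y_R^-(0)R^{-d-2}\mathcal E .
\]
Together with \eqref{first}, this shows
\[
|\Gamma(t,x)|\lesssim\bigl(Y_R^+(z)\,Y_R^-(0)\bigr)^{\frac12}\varrho^{-d-2},
\]
and (c) follows from \eqref{Y}.

\smallskip

Suppose now that $t>N^2$, so that $\varrho=\sqrt t$. Put $n_1:=\lfloor t/4\rfloor$, $n_2:=\lfloor t/2\rfloor$ and $\Xi_n:=\|X(n,\cdot)\|_{p,\T}^3$. Since $u$ has mean zero and $\frac1q-\frac12<\frac1d$, the Poincar\'e--Sobolev inequality on $\T$, \eqref{cell} and H\"older's inequality as in \eqref{D.E} give, for integers $n\geq0$,
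\[
\|u(n)\|^2\lesssim N^{d+2}\|\nabla u(n)\|_{q,\T}^2\lesssim N^2\,\Xi_n\sum_{y\in\T}E_u(n,y)=\tfrac12N^2\,\Xi_n\bigl(\|u(n)\|^2-\|u(n+1)\|^2\bigr).
\]
Let $\bar\Xi$ be the mean of $\Xi_n$ over $n_1\leq n<n_2$; its moments are bounded. Over this range we have $\sum_n\Xi_n^{-1}\geq(n_2-n_1)/\bar\Xi$, and therefore
\begin{equation}\label{decay}
\|u(n_2)\|^2\leq\exp\Bigl(-\frac{ct}{N^2\bar\Xi}\Bigr)\|u(n_1)\|^2\lesssim\Bigl(\frac{N^2\bar\Xi}t\Bigr)^{d+2}\|u(n_1)\|^2 .
\end{equation}
If $N<100$ this already gives (c), since $|\nabla u(t,x)|\lesssim\|u(n_2)\|$ and $\|u(n_1)\|\lesssim1$.

Otherwise let $R:=N/10$. The cylinder $Q_R(z)$ lies after time $n_2$, and the total energy of $u$ after that time is at most $\|u(n_2)\|^2$. Thus
\[
|\nabla u(t,x)|^2\lesssim Y_R^+(z)N^{-d-2}\|u(n_2)\|^2 .
\]
Let $v$ solve \eqref{pde} with the sign $-$ for $s\leq n_1$, with $v(n_1)=u(n_1)$. Then $\|u(n_1)\|^2=\zeta\cdot\nabla v(0,0)$. The total energy of $v$ is at most $\|u(n_1)\|^2$, and $Q_R(0)$ lies before time $n_1$. As before we get $\|u(n_1)\|^2\lesssim Y_R^-(0)N^{-d-2}$. Combining these two bounds with \eqref{decay} yields
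\[
|\Gamma(t,x)|\lesssim\bigl(Y_R^+(z)\,Y_R^-(0)\,\bar\Xi^{d+2}\bigr)^{\frac12}\varrho^{-d-2}.
\]
Since $p_0<p_1$, (c) follows from \eqref{Y} and H\"older's inequality.

\bigskip

{\bf Step 7. Covariances.} By mollifying the functions that define $F$ and $G$, we may assume that they are $C^1$. Then
\[
\partial F=\sum_{|y|\leq M}\nabla^*(f_y\delta_y),\qquad\partial(\tau_xG)=\sum_{|y'|\leq M}\nabla^*(g_{y'}\delta_{x+y'}),
\]
where the random matrices $f_y$ and $g_{y'}$ have bounded moments of all orders by \eqref{moments}. We insert this into \eqref{HS}. H\"older's inequality, stationarity and (c) give
\[
\bigl|\Cov\bigl(F(\phi_0),\tau_xG(\phi_t)\bigr)\bigr|\lesssim_M\int_t^\infty(1+|x|+\sqrt s)^{-d-2}\d s\lesssim(1+|x|+\sqrt t)^{-d}.
\]
This is (b), and for $t=0$ it is (a) for $V\in C^2$.

For general $V$, let $V_\delta$ be its convolution with an even, non-negative mollifier at scale $\delta\leq1$. It is smooth and convex, and it satisfies \eqref{growth}\&\eqref{strict} with a constant that depends only on $K$. Moreover $V_\delta\geq V$, and $V_\delta\to V$ pointwise as $\delta\downarrow0$. For fixed $N$, dominated convergence carries (a), as well as \eqref{moments}, over from $V_\delta$ to $V$.

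\smallskip
\noindent\qed

\bigskip

\noindent{\it Proof of Corollary \ref{cor}.} The bound \eqref{moments} gives tightness, and uniform integrability of products of observables. So (a) passes to every limit point $\mu$. Bounded Lipschitz observables are dense in $L^2(\mu)$, and hence $\mu$ is mixing.

\smallskip

For the last assertion we use a classical lower bound of Mermin--Wagner type (cf.\ \cite{BLL}). Let $h:\Z^d\to\R$ be finitely supported, not identically zero, and invariant under permutations of the coordinates. Put
\[
F_h:=\sum_x\nabla_1h(x)\,\nabla_1\phi^1(x).
\]
Let first $V\in C^2$ and let $N$ be large. Denote by $\partial_h$ the derivative in the direction $h$ in the component $\phi^1$. By \eqref{X} and stationarity we have $\E\tr a(0,0)\lesssim1$. Two integrations by parts give
\[
\Cov(F_h,\partial_hH)=\sum|\nabla_1h|^2,\qquad\E(\partial_hH)^2=\E\,\partial_h^2H\lesssim\sum|\nabla h|^2=d\sum|\nabla_1h|^2 .
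\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{lower}
\Var F_h\gtrsim\sum|\nabla_1h|^2 .
\end{equation}
This bound extends to general $V$ as in Step 7, and then to $\mu$.

\smallskip

Suppose now that the functions $C_i(x):=\Cov_\mu(\nabla_i\phi^1(0),\nabla_i\phi^1(x))$ are summable for $i=1,2$. Their Fourier transforms $\hat C_i$ are then continuous. The identity $\nabla_2\nabla_1\phi^1=\nabla_1\nabla_2\phi^1$ implies
\[
|e^{\mathrm ik_2}-1|^2\,\hat C_1(k)=|e^{\mathrm ik_1}-1|^2\,\hat C_2(k).
\]
Thus $\hat C_1(k)=0$ if $k_1=0$ and $0<k_2<\pi$, and by continuity $\sum_xC_1(x)=\hat C_1(0)=0$. Take $h=\psi(\cdot/L)$ with a smooth, radial, compactly supported $\psi\not\equiv0$. By dominated convergence,
\[
\frac{\Var_\mu F_h}{\sum|\nabla_1h|^2}=\sum_xC_1(x)\,\frac{\sum_y\nabla_1h(y)\nabla_1h(y+x)}{\sum_y|\nabla_1h(y)|^2}\ \longrightarrow\ \sum_xC_1(x)=0\qquad\text{as }L\to\infty .
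\]
This contradicts \eqref{lower}.

\smallskip
\noindent\qed

\end{document}
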